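# Steady plane flow past an obstacle in a uniform shear: existence, drag and lift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct steady solutions of the two-dimensional Navier–Stokes equations that adhere to a bounded obstacle and converge at infinity to the shear flow $(V+\kappa y,0)$. The Reynolds numbers $|V|$ and $|\kappa|$ must lie below an absolute constant, but their ratio and the shape of the obstacle are arbitrary. The case $\kappa=0$ is the theorem of Finn and Smith. We also determine the force on the obstacle up to an algebraically small error. This proves the drag and lift formulas derived formally by Bretherton in 1962, gives their constants in closed form, and shows that the lift changes sign when the shear is weak. The proofs rest on a bilinear estimate for the Oseen–Couette operator that is uniform in $\kappa/V^2$.

## 1. Introduction

Stokes observed that the linear equations of slow viscous flow past a cylinder have no solution with a prescribed non-zero velocity at infinity. For a uniform stream, Finn and Smith proved that the Navier–Stokes equations do have one at small Reynolds number. We treat the case of a sheared stream. Here Bretherton's matched expansions have been in use for sixty years, but as far as we know the flow they describe had not been shown to exist, even for a circular cylinder at rest. We construct this flow in the whole low Reynolds number regime and justify the expansions.

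Below we state the problem, the main results and the estimate behind them. We then comment on the proof and on earlier work.

### 1.1. The exterior problem with shear at infinity

Write $z=(x,y)$ and $U(y)=V+\kappa y$. An *obstacle* is the closure $K\subset\overline{B_1}$ of a non-empty Lipschitz open set, with connected complement $\Omega$. We study
$$
-\Delta u+u\cdot\nabla u+\nabla p=0,\quad \operatorname{div}u=0\ \text{ in }\Omega,\qquad u=u_*\ \text{ on }\partial\Omega,\qquad u-Ue_1\to0\ \text{ at infinity}. \tag{1.1}
$$
We assume $(V,\kappa)\neq(0,0)$ and set
$$
\varepsilon=\max(|V|,|\kappa|^{1/2}),\qquad \ell=\log(1/\varepsilon).
$$
The datum $u_*$ is a rigid velocity field with $|u_*(0)|\le\varepsilon$ and $|\nabla u_*|\le\varepsilon^2$. The main case is $u_*=0$.

The shape of $K$ enters the force through two classical quantities, recalled in Section 5.1. Let
$$
E(z)=\frac1{4\pi}\Big(-\log|z|\,I+\frac{z\otimes z}{|z|^2}\Big)
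$$
be the Stokes tensor.

- The vector $\mathsf m_K(g)$ is the limit at infinity of the Stokes flow with finite Dirichlet integral that equals $g$ on $K$.
- The matrix $\mathsf C_K$ is the constant for which some matrix of Stokes flows vanishing on $K$ equals $-E+\mathsf C_K+O(|z|^{-1})$.

For the unit disc, $\mathsf C_K=I/8\pi$, and $\mathsf m_K(g)=g(0)$ when $g$ is affine.

### 1.2. Solutions: definition, main results and consequences

**Definition 1.1.** A *solution* of (1.1) is a divergence-free field $u\in H^1_{\rm loc}(\mathbb R^2)$, equal to $u_*$ on $K$, that solves the equations classically in $\Omega$, with $\nabla(u-Ue_1)\in L^2$ and $u-Ue_1\to0$ uniformly as $|z|\to\infty$. The *force* on the obstacle is
$$
F=\int_{|z|=R}\big(\mathbb T(u,p)-u\otimes u\big)\frac z{|z|},\qquad \mathbb T(u,p)=\nabla u+\nabla u^T-pI,
$$
for any circle enclosing $K$.

**Theorem 1.2 (Existence).** *There are absolute constants $\varepsilon_0,C>0$ such that, for every obstacle and all $V,\kappa,u_*$ as above with $\varepsilon\le\varepsilon_0$, problem (1.1) has a solution with*
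$$
\int_{\mathbb R^2}|\nabla(u-Ue_1)|^2\le C\varepsilon^2/\ell .
$$

The remaining statements concern this solution.

**Theorem 1.3 (The force).** *There are a bounded matrix $\mathsf G$ and a real-analytic map $\mathcal Q$ with the following properties. Both depend only on $(V/\varepsilon,\kappa/\varepsilon^2)$, and $|\mathcal Q(X)|\le C|X|^2$ on a ball of absolute radius. Put $\bar s=\mathsf m_K(Ue_1-u_*)$. If $\varepsilon\le\varepsilon_1(K)$, then $|F|\lesssim_K(|\bar s|+\varepsilon^2)/\ell$ and*
$$
\Big(\frac\ell{4\pi}I+\mathsf C_K+\mathsf G\Big)F+\varepsilon\,\mathcal Q(F/\varepsilon)=\bar s+O_K\big(\varepsilon^{1/6}(|\bar s|+\varepsilon^2)\big). \tag{1.2}
$$

*Remark.* Fix $K$ and $(V/\varepsilon,\kappa/\varepsilon^2)$, and let $u_*=0$. By (1.2) and the analytic implicit function theorem, $F/\varepsilon$ equals a *convergent* power series in $1/\ell$, up to $O(\varepsilon^{1/6})$.

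Let $\gamma$ be Euler's constant and $\tau=\log2+\frac14\log3-\frac\gamma2=0.679\ldots$

**Corollary 1.4 (Bretherton's formulas).** *Let $K$ be the unit disc and $u_*$ a rotation about its centre, possibly zero. Let $\kappa>0$ be small and $|V|\le\kappa^{1/2}$, so that $\ell=\frac12\log(1/\kappa)$. Then*
$$
\begin{pmatrix}\ell+\tau-\frac13\log2&\frac{2\pi}9-\frac{\sqrt3}6\\[2pt]-\frac{4\pi}9-\frac{\sqrt3}6&\ell+\tau+\frac13\log2\end{pmatrix}F=4\pi Ve_1+O\big(V^2\kappa^{-1/2}+\kappa^{1/12}(|V|+\kappa)\big).
$$

*Remark.* For $\kappa\lesssim|V|\le\kappa^{2/3}$ the error is $O(\kappa^{1/12}|V|)$. With rounded constants, the drag and lift are then
$$
F_1\approx\frac{4\pi V(\ell+0.910)}{(\ell+0.679)^2+0.637},\qquad F_2\approx\frac{21.17\,V}{(\ell+0.679)^2+0.637}.
$$
These numbers agree within one per cent with those usually quoted from [3], for instance in [18].

**Corollary 1.5 (Reversal of the lift).** *Let $K$ be the unit disc, $u_*=0$, $V>0$ and $\kappa=\alpha V^2$ with $\alpha>0$ fixed. As $V\to0$, the quantity $\ell^2F_2/V$ has a limit $\mathsf L(\alpha)$, and*
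$$
\lim_{\alpha\to\infty}\mathsf L(\alpha)=4\pi\Big(\frac{4\pi}9+\frac{\sqrt3}6\Big),\qquad \mathsf L(\alpha)=-16\pi\alpha\log\frac1\alpha+O(\alpha)\quad(\alpha\to0).
$$

Thus a strong shear pushes the cylinder towards the faster fluid, and a weak shear towards the slower fluid.

**Proposition 1.6 (Far field).** *Let $\kappa\ne0$. As $R\to\infty$, the fields $R^{2/3}(u-Ue_1)(R\,\cdot)$ converge in the sense of distributions. The limit is the velocity induced by a vortex sheet on $\{y=0\}$ of strength*
$$
-\frac{3^{1/6}\,\Gamma(2/3)^2}{2\pi}\,\frac{F_1}{|\kappa|^{1/3}}\,\frac{\operatorname{sgn}(\kappa x)}{|x|^{2/3}} .
$$
*In particular, if $F_1\neq0$ then $u-Ue_1$ is not $o(|z|^{-2/3})$.*

### 1.3. A uniform bilinear estimate

Replacing $u$ by $\varepsilon^{-1}u(\cdot/\varepsilon)$ turns $K$ into $\varepsilon K$, $F$ into $F/\varepsilon$, and $(V,\kappa)$ into a pair with
$$
\max(|V|,|\kappa|)=1. \tag{1.3}
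$$
The linearisation at $Ue_1$ is the Oseen–Couette operator
$$
\mathcal Lw=-\Delta w+U\partial_xw+\kappa w_2e_1 .
$$
Our main tool concerns this operator on the whole plane.

**Theorem 1.7.** *Assume (1.3). There are a Banach space $\mathcal Y$ of vector-valued distributions, a linear map $\mathcal S$ on $\mathcal Y$ and a bilinear map $\mathcal B:\mathcal Y\times\mathcal Y\to\mathcal Y$ such that the following hold with absolute constants.*

1. *If $f$ is supported in $B_2$, then $\|f\|_{\mathcal Y}\lesssim\|f\|_{L^{4/3}}$.*
2. *The field $w=\mathcal Sf$ is divergence-free, continuous and vanishes at infinity. The difference $\mathcal Lw-f$ is a gradient, and*
$$
\|w\|_{L^\infty}+\|\nabla w\|_{L^2}+\sup_{R>0}R^{-1/6}\|\nabla w\|_{L^2(B_R)}\lesssim\|f\|_{\mathcal Y}.
$$
3. *The difference $w\cdot\nabla w-\mathcal B(f,f)$ is a gradient, and $\|\mathcal B(f,f')\|_{\mathcal Y}\lesssim\|f\|_{\mathcal Y}\|f'\|_{\mathcal Y}$.*

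### 1.4. Highlights and observations

The energy balance contains the term $\kappa\int w_1w_2$. It has no sign and is not controlled by the Dirichlet integral, so Leray's a priori bound is not available.

A weak shear is also not a regular perturbation of a uniform stream. However small $\kappa\neq0$ is, the stream stops on the line $y=-V/\kappa$, where the mechanism used by Finn and Smith is absent. We use a weight, depending on both the horizontal frequency and the height, that records the loss near this line.

The obstacle is handled by a Stokes problem in a bounded disc, which is small because a small set has small capacity. This is why $\varepsilon_0$ does not depend on the shape.

### 1.5. Review of literature

**1.5.1. Uniform streams.** The exterior problem goes back to Leray [16]; see also Amick [1] and the monograph [6]. The closest rigorous result is that of Finn and Smith [5], who proved existence for $\kappa=0$ and small $V\ne0$. Korobkov and Ren [13] proved that this solution is the only one with finite Dirichlet integral. Rotation of the obstacle also resolves the Stokes paradox, as shown by Hishida [9] and by Higaki, Maekawa and Nakahara [7].

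The drag in a uniform stream was computed formally by Lamb [15] and Kaplun [10]. Kropinski, Ward and Keller [14] summed all the logarithmic corrections numerically through a nonlinear problem with a point force. Our proof of (1.2) is a rigorous form of their idea.

**1.5.2. Sheared streams.** Bretherton [3] derived the formulas of Corollary 1.4 by matched expansions. Robertson and Acrivos [19] studied the cylinder on the line of zero velocity. For a sphere, the formal theory is due to Saffman [20]. McLaughlin [17] extended it to weak shear, where he found a lift of the opposite sign.

**1.5.3. Fourier methods.** The linearised vorticity equation is of Kolmogorov type. Its kernel is that of [12], and its solution along sheared frequencies is due to Kelvin [11]. Two devices used below appear, for the kinetic Kolmogorov operator, in the work of Auscher, Imbert and Niebel [2]. One is a weight containing $|k|^{1/3}$ whose variation is absorbed by the kernel. The other is the exclusion of homogeneous solutions by their growth along characteristics. Weighted bounds on a partial Fourier transform were used for steady flow near a wall by Hillairet and Wittwer [8].

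### 1.6. Questions left open

We do not treat large Reynolds numbers. Our solution is unique only as the fixed point constructed in Section 4; we do not prove uniqueness among all solutions in the sense of Definition 1.1. The exponent $1/6$ in (1.2) has not been optimised.

### 1.7. Organisation of the article

Theorem 1.7 is proved in Sections 2 and 3, Theorem 1.2 in Section 4, and Theorem 1.3 in Section 5. Section 6 computes $\mathsf G$ and gives the corollaries. Section 7 treats the far field.

### 1.8. Notation

From now on we use the rescaled variables, so (1.3) holds and the obstacle is $\varepsilon K$. Constants are absolute unless stated otherwise. We write $a^\perp=(-a_2,a_1)$. The Fourier transform in $x$ is $\hat f(k,y)=\int e^{-ikx}f\,dx$, and the transform in both variables is $\tilde f(\xi)$, with $\xi=(k,\eta)$. The symbol $\|\cdot\|_p$ denotes the norm of $L^p(\mathbb R_y)$ at fixed $k\neq0$.

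## 2. Weighted spaces and the Oseen–Couette operator

### 2.1. The weights and the space $\mathcal Y$

Set
$$
W_0(k)=\max(|k|,|\kappa k|^{1/3}),\qquad \Lambda(k,y)=\max(W_0,|kU(y)|^{1/2}),\qquad W(k)=\Lambda(k,0),\qquad \mu=\frac{W_0}{W^2},
$$
$$
\rho(k,y)=1+\min(W,1)|y|,\qquad \sigma(k,y)=1+\min(|k|,1)|y|,\qquad M=\rho^{2/3}\Big(1+\frac W\Lambda\Big).
$$
The functions $W_0,\Lambda,W,\rho,\sigma$ are non-decreasing in $|k|$, and at most double when $|k|$ doubles. By (1.3),
$$
W=W_0=|k|\quad(|k|\ge1),\qquad |k|^{1/2}\le W=\max(|\kappa k|^{1/3},|Vk|^{1/2})\le1\quad(|k|\le1). \tag{2.1}
$$
Also $\sigma\le\rho$ and $\mu\le1/W$.

The space $\mathcal Y$ consists of the real tempered distributions $f$ for which $\hat f$ is a function and
$$
\|f\|_{\mathcal Y}=\|N_f\|_{L^\infty(\mathbb R)}+\|N_f\|_{L^4(\mathbb R)}<\infty,\qquad N_f(k)=\|M\hat f(k,\cdot)\|_1 .
$$

**Lemma 2.1.** *For fixed $k$ and all $y,y'$,*
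$$
\Lambda(y)\le\Lambda(y')(1+W_0|y-y'|)^{1/2},\qquad W\le2\Lambda\rho^{1/3},\qquad \rho(y)\le\rho(y')\big(1+2\Lambda(y')|y-y'|\big).
$$

*Proof.* The first inequality follows from $|kU(y)|\le\Lambda(y')^2+W_0^3|y-y'|$.

For the second we may assume $W>2\Lambda(y)$, which forces $|k|<1$. The first inequality gives $W^2\le\Lambda^2+\Lambda^3|y|$. Hence $\frac34W^3\le\Lambda^3W|y|\le\Lambda^3\rho$.

The third follows from $\rho(y)\le\rho(y')+W|y-y'|$ and the second. ∎

### 2.2. The resolvent kernel

Let $L=-\partial_y^2+k^2+ikU(y)$. With $\bar y=(y+y')/2$ and $d=|y-y'|$, a fundamental solution of $L$ is the time integral of Kolmogorov's kernel:
$$
G_k(y,y')=\int_0^\infty\exp\Big(-k^2t-ikU(\bar y)t-\frac{\kappa^2k^2t^3}{12}-\frac{d^2}{4t}\Big)\frac{dt}{\sqrt{4\pi t}} .
$$
We denote by $L^{-1}$ the operator with this kernel.

**Lemma 2.2.** *If $\theta=L^{-1}h$, then*
$$
\|M\Lambda\theta\|_\infty+\|M\partial_y\theta\|_\infty+\|M\Lambda^2\theta\|_1+\|M\Lambda\partial_y\theta\|_1\lesssim\|Mh\|_1 .
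$$

*Proof.* Put $\bar\Lambda=\Lambda(\bar y)$. Rotate the path of integration to $\arg t=-\frac\pi{12}\operatorname{sgn}(kU(\bar y))$. On this ray each of the four terms in the exponent has real part at most $-c$ times its modulus. Moreover
$$
k^2|t|+|kU(\bar y)t|+\kappa^2k^2|t|^3\ge\bar\Lambda^2|t|-1 .
$$
The integrand is therefore $O\big(|t|^{-1/2}e^{-c(\bar\Lambda^2|t|+d^2/|t|)}\big)$. Differentiation in $y$ produces a factor at most $d/|t|+\bar\Lambda^3|t|$. Integrating in $t$ gives
$$
\bar\Lambda|G_k|+|\partial_yG_k|\lesssim e^{-c\bar\Lambda d}.
$$

By Lemma 2.1, the values of $\Lambda$ at $y,y',\bar y$ are comparable up to a fixed power of $1+\bar\Lambda d$. The same holds for $\rho$, hence for $M$. Also $1+\Lambda(y')d\le(1+\bar\Lambda d)^{3/2}$. Thus, for $m=M$ and for $m=M\Lambda$,
$$
m(y)\big(\Lambda(y)|G_k|+|\partial_yG_k|\big)\lesssim m(y')\,(1+\Lambda(y')d)^{-2}.
$$
The choice $m=M$ gives the two sup bounds. The choice $m=M\Lambda$ gives the two $L^1$ bounds after integration in $y$. ∎

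### 2.3. The solution operator

For divergence-free $w$ with vorticity $\omega$, the curl of $\mathcal Lw$ is $-\Delta\omega+U\partial_x\omega$. We must therefore solve $L\hat\omega=ik\hat f_2-\partial_y\hat f_1$. Define
$$
\hat\phi=L^{-1}\hat f_1,\qquad \hat\zeta=ikL^{-1}(\hat f_2-\kappa\hat\phi),\qquad \omega=\zeta-\partial_y\phi .
$$
Since $\partial_yL=L\partial_y+i\kappa k$, this $\omega$ is a solution. We set
$$
\mathcal Sf=w=\phi e_1+r,\qquad r=\nabla^\perp\Delta^{-1}\zeta-\nabla\Delta^{-1}\partial_x\phi .
$$
Here $\Delta^{-1}$ acts at fixed $k$ by convolution with $-e^{-|k||y|}/2|k|$. Then $\operatorname{div}w=0$ and $\operatorname{curl}w=\omega$.

**Proposition 2.3.** *Write $N=N_f(k)$. For $\theta=\hat\phi$ and for $\theta=\hat\zeta/W_0$,*
$$
\|\rho^{2/3}\theta\|_\infty+\|\rho^{2/3}\Lambda\theta\|_1\lesssim N/W. \tag{2.2}
$$
*Moreover,*
$$
\|\rho^{2/3}\hat\omega\|_1\lesssim N/W,\qquad \|\sigma^{1/3}\hat r\|_\infty\lesssim N\mu,\qquad \|\widehat{\nabla\phi}\|_2+\|\widehat{\nabla r}\|_2\lesssim N/\sqrt W. \tag{2.3}
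$$

*Proof.* Lemma 2.2 applies to $\hat\phi$. Since $|k|\le W_0$ and $|\kappa k|\le W_0\Lambda^2$, we also have
$$
\|M\,L(\hat\zeta/W_0)\|_1\le\|M\hat f_2\|_1+\|M\Lambda^2\hat\phi\|_1\lesssim N .
$$
So the lemma applies to $\hat\zeta/W_0$ as well. As $M\Lambda\ge\rho^{2/3}W$ and $W_0\le\Lambda$, we obtain (2.2) and the bound on $\hat\omega$.

Let $a=|k\hat\phi|+|\hat\zeta|$, so that $|\hat r|\le e^{-|k||\cdot|}*a$. By Lemma 2.1, $\sigma^{1/3}\le2\rho^{2/3}\Lambda/W$. Hence (2.2) gives $\|\sigma^{1/3}a\|_1\lesssim NW_0/W^2$. The bound on $\hat r$ follows because $\sigma(y)^{1/3}e^{-|k||y-y'|}\le\sigma(y')^{1/3}$.

Finally, $a+|\partial_y\hat\phi|$ is $O(N/W)$ in $L^1$ and $O(N)$ in $L^\infty$, hence $O(N/\sqrt W)$ in $L^2$. We conclude with $\|\widehat{\nabla r}\|_2^2=\|k\hat\phi\|_2^2+\|\hat\zeta\|_2^2$. ∎

### 2.4. Proof of Theorem 1.7 (1) and (2)

By Lemma 2.1, $M\le3\rho\lesssim1$ for $|y|\le2$. So (1) follows from the inequalities of Minkowski and Hausdorff–Young.

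By (2.1) and Hölder's inequality, $N_f/W\in L^1$ and $N_f/\sqrt W\in L^{3/2}\cap L^2$, with norms $O(\|f\|_{\mathcal Y})$. Hence $\hat\phi$ and $\hat r$ belong to $L^1(\mathbb R_k;C_0(\mathbb R_y))$. By the Riemann–Lebesgue lemma, $\phi$ and $r$ are bounded, continuous and vanish at infinity.

By Plancherel and Hausdorff–Young, $\nabla\phi$ and $\nabla r$ belong to $L^2(\mathbb R^2)\cap L^3_xL^2_y$. The second norm gives the bound on $B_R$, by Hölder's inequality in $x$.

All the partial Fourier transforms are locally integrable. The vorticity equation, valid for almost every $k$, therefore holds in distributions. Thus $\mathcal Lw-f$ is curl-free, hence a gradient. ∎

## 3. The bilinear estimate

### 3.1. Definition of $\mathcal B$

Let primes denote the quantities built from $f'$, and set
$$
\mathcal B(f,f')=\omega\,r'^\perp+\zeta\phi'\,e_2+\tfrac12\partial_x(\phi\phi')\,e_1 .
$$
Each term is a sum of products of an $L^2$ function and a bounded one. From $w\cdot\nabla w=\omega w^\perp+\frac12\nabla|w|^2$ and $\omega\phi=\zeta\phi-\frac12\partial_y\phi^2$ we get
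$$
w\cdot\nabla w=\mathcal B(f,f)+\tfrac12\nabla(|w|^2-\phi^2).
$$
To finish the proof of Theorem 1.7 it suffices to show that, if $N_f\le1$ and $N_{f'}\le1$, then
$$
N_{\mathcal B(f,f')}(k)\lesssim n(k):=\frac{\log(2+|k|)}{1+|k|}. \tag{3.1}
$$

### 3.2. Two lemmas on the weights

Let $J_k=\{y:\Lambda(k,y)<W(k)/2\}$. This set is either empty or a neighbourhood of the zero of $U$. We have $M\le3\rho^{2/3}$ outside $J_k$, and $M\le2\rho^{2/3}W/W_0$ everywhere.

**Lemma 3.1.** *If $y\in J_k$, then $|V|=1$, $\kappa^2<|k|<1$, $W(k)=|k|^{1/2}$ and $|\kappa y|\ge3/4$.*

*Proof.* Since $W_0<W/2$, we have $W=|Vk|^{1/2}$, and both $|k|$ and $|\kappa k|^{1/3}$ are less than $|k|^{1/2}$. Hence $\kappa^2<|k|<1$, and $|V|=1$ by (1.3). Finally $|kU(y)|<|k|/4$ gives $|\kappa y|\ge3/4$. ∎

**Lemma 3.2.** *We have*
$$
\int_{2|k|}^\infty\frac{\mu(l)}{W(l)}\,\sup_y\frac{M(k,y)}{\rho(l,y)^{2/3}\sigma(l,y)^{1/3}}\,dl\lesssim\frac1{1+|k|}.
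$$

*Proof.* The quotient under the supremum is at most $3$ if $y\notin J_k$. It is also at most $3$ if $l\ge1$, since $M\le3(1+|y|)$. For $l\ge1$ we have $\mu/W=l^{-2}$. For $l\le1$, (2.1) gives
$$
\frac{\mu(l)}{W(l)}\le l^{-1/2}+\min\big(|\kappa l|^{-2/3},\,|\kappa|^{1/3}l^{-7/6}\big).
$$
Splitting at $l=\kappa^2$ shows that the last term has integral at most $9$. This settles these cases.

There remains the case $y\in J_k$ and $2|k|\le l\le1$. By Lemma 3.1,
$$
W(l)=l^{1/2},\qquad \frac{\rho(k,y)}{\rho(l,y)}\lesssim\Big(\frac{|k|}l\Big)^{1/2},\qquad \sigma(l,y)\gtrsim\max\Big(1,\frac l{|\kappa|}\Big).
$$
The last bound gives $W_0(l)\sigma(l,y)^{-1/3}\lesssim|\kappa l|^{1/3}$. The integrand is therefore at most a constant times
$$
\frac{|\kappa l|^{1/3}}{l^{3/2}}\cdot\frac{|k|^{1/2}}{|\kappa k|^{1/3}}\cdot\Big(\frac{|k|}l\Big)^{1/3}=\frac{|k|^{1/2}}{l^{3/2}},
$$
whose integral over $l\ge2|k|$ is bounded. ∎

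### 3.3. Proof of (3.1)

Weights written without an argument are evaluated at $k$.

**The term $\omega r'^\perp$.** By (2.3), its contribution is at most a constant times
$$
\int_{\mathbb R}\frac{\mu(k-l)}{W(l)}\,\sup_y\frac{M(k,y)}{\rho(l,y)^{2/3}\sigma(k-l,y)^{1/3}}\,dl .
$$
For $|l|\ge2|k|$ we have $|k-l|\simeq|l|$, and Lemma 3.2 applies. The region $|l|\le2|k|$ contributes at most a constant times
$$
\frac W{W_0}\int_{|l|\le2|k|}\frac{\mu(k-l)}{W(l)}\Big(\frac{\min(W,1)}{\min(W(l),1)}\Big)^{2/3}dl. \tag{3.2}
$$

Suppose $|k|\le1$. For $|j|\le3|k|$, (2.1) gives $W(j)\gtrsim W|j/k|^{1/2}$, while $W_0(j)\lesssim W_0|j/k|^{1/3}$. Hence $\mu(j)\lesssim\mu\,|k/j|^{2/3}$, and (3.2) is at most a constant times
$$
\frac\mu{W_0}\int_{|l|\le2|k|}\Big|\frac k{k-l}\Big|^{2/3}\Big|\frac kl\Big|^{5/6}dl\lesssim\frac{|k|}{W^2}\le1 .
$$

Suppose $|k|\ge1$. Then $W=W_0$, and (3.2) is bounded by the convolution of $\min(|l|^{-5/6},|l|^{-1})$ with itself. This is $O(n(k))$.

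**The terms $\zeta\phi'$ and $\partial_x(\phi\phi')$.** Their transforms are bounded by a constant times
$$
\int W_0\big(\max(|l|,|k-l|)\big)\,|\theta(l,y)|\,|\theta'(k-l,y)|\,dl,
$$
where $\theta$ and $\theta'$ both satisfy (2.2). By symmetry we may restrict to $|l|\ge|k-l|$, so that $|l|\ge|k|/2$. We use the $L^1$ bound for $\theta$ and the sup bound for $\theta'$. This leaves
$$
\int_{|l|\ge|k-l|}\frac{W_0(l)}{W(l)W(k-l)}\,\sup_y\frac{M(k,y)}{\Lambda(l,y)\,\rho(l,y)^{2/3}\rho(k-l,y)^{2/3}}\,dl .
$$
For $|l|\ge2|k|$, the inequalities $1/\Lambda\le2\rho^{1/3}/W$ and $\sigma\le\rho$, taken at frequency $l$, reduce this to Lemma 3.2.

For $|l|\le2|k|$, the weights at $l$ and at $k$ are comparable. With $j=k-l$ we must bound
$$
\frac{W_0}W\int_{|j|\le2|k|}\frac1{W(j)}\,\sup_y\frac{1+W/\Lambda}{\Lambda\,\rho(j,y)^{2/3}}\,dj .
$$
The points $y\notin J_k$ contribute at most a constant times $W^{-1}\int_{|j|\le2|k|}dj/W(j)$, which is $O(n(k))$ by (2.1).

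For $y\in J_k$, Lemma 3.1 gives $\rho(j,y)\gtrsim|j|^{1/2}/|\kappa|$. Since $\Lambda\ge W_0$, these points contribute at most a constant times
$$
\frac{|\kappa|^{2/3}}{W_0}\int_{|j|\le2|k|}|j|^{-5/6}dj\lesssim\Big(\frac{\kappa^2}{|k|}\Big)^{1/6}\le1 .
$$
They occur only when $|k|<1$. This proves (3.1) and Theorem 1.7. ∎

## 4. Construction of solutions

### 4.1. The outer problem

Let $\mathcal X$ be the space of divergence-free fields $h\in W^{1,8/5}_0(B_2)$ that solve the Stokes system $-\Delta h+\nabla q=0$ in $\{\frac12<|z|<2\}$. It is a Banach space for the norm $\|\nabla h\|_{L^{8/5}}$. We normalise $q$ to have mean zero on $\{1<|z|<\frac32\}$.

Fix $\chi\in C_c^\infty(B_{3/2})$ equal to $1$ near $\overline{B_1}$. Write $h=\nabla^\perp\psi$ with $\psi=0$ on $\partial B_2$, and put
$$
v=\nabla^\perp(\chi\psi),\qquad \mathcal Ch=\mathbf 1_{\{|z|>1\}}\big(-\Delta v+\nabla(\chi q)\big).
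$$
Interior regularity for the Stokes system gives $\|\mathcal Ch\|_{L^\infty}\lesssim\|h\|_{\mathcal X}$. With $w=\mathcal Sf$, consider the equation
$$
-f=\mathcal Ch+U\partial_xv+\kappa v_2e_1+v\cdot\nabla v+v\cdot\nabla w+w\cdot\nabla v+\mathcal B(f,f). \tag{4.1}
$$

**Proposition 4.1.** *There is an absolute $\delta>0$ such that, for $\|h\|_{\mathcal X}\le\delta$, equation (4.1) has a unique small solution $f=\mathfrak f(h)\in\mathcal Y$. The map $\mathfrak f$ is analytic and Lipschitz with an absolute constant, and*
$$
\|\mathfrak f(h)-D\mathfrak f(0)h\|_{\mathcal Y}\lesssim\|h\|_{\mathcal X}^2 .
$$
*For some distribution $p_1$, the field $u=Ue_1+v+w$ satisfies*
$$
-\Delta u+u\cdot\nabla u+\nabla p_1=-\Delta v-\mathcal Ch\quad\text{in }\mathbb R^2. \tag{4.2}
$$

*Proof.* All terms on the right of (4.1) but the last are supported in $B_2$. They lie in $L^{4/3}$ because $W^{1,8/5}\subset L^8$, $w\in L^\infty$ and $\nabla w\in L^2$.

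By Theorem 1.7, the right side is thus a bounded linear function of $h$ plus a bounded quadratic function of $(h,f)$, with values in $\mathcal Y$. The contraction principle and the analytic implicit function theorem give the claims on $\mathfrak f$.

Equation (4.2) follows from (4.1), since $\mathcal Lw-f$ and $w\cdot\nabla w-\mathcal B(f,f)$ are gradients. ∎

The right side of (4.2) equals $-\nabla(\chi q)$ for $|z|>\frac12$, and equals $-\Delta h$ in $B_1$. So $u$ solves the Navier–Stokes equations, with pressure $p_1+\chi q$, outside $B_1$ and wherever $h$ is a Stokes flow.

### 4.2. The inner problem

Let $\varepsilon<\frac14$, and let $g\in H^1\cap L^\infty(B_{2\varepsilon})$ be divergence-free. Among the divergence-free fields in $H_0^1(B_2)$ that equal $g$ on $\varepsilon K$, let $\mathcal Hg$ minimise the Dirichlet integral. This field is linear in $g$ and is a Stokes flow in $B_2\setminus\varepsilon K$. In particular it belongs to $\mathcal X$.

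**Lemma 4.2.** *We have $\|\nabla\mathcal Hg\|_{L^2}\lesssim\ell^{-1/2}\|g\|_{L^\infty(B_{2\varepsilon})}+\|\nabla g\|_{L^2(B_{2\varepsilon})}$.*

*Proof.* Write $g=\nabla^\perp(\psi_1+\psi_2)$, where $\psi_1$ is linear and both $\psi_2$ and $\nabla\psi_2$ have mean zero on $B_{2\varepsilon}$. Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Then
$$
\nabla^\perp\Big(\vartheta\Big(\frac{\log|z|}{\log\varepsilon}\Big)\psi_1\Big)+\nabla^\perp\big(\chi(z/\varepsilon)\psi_2\big)
$$
is a competitor. The gradient of the first term is $O\big(\|g\|_{L^\infty}/(\ell|z|)\big)$ on $\{\varepsilon\le|z|\le1\}$ and vanishes elsewhere. The second term is controlled by Poincaré's inequality. ∎

### 4.3. Proof of Theorem 1.2

Put $s=Ue_1-u_*$. In the rescaled variables, $s$ is affine with bounded coefficients. We solve
$$
h=-\mathcal H\big(s+\mathcal S\mathfrak f(h)\big). \tag{4.3}
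$$
By Lemma 4.2 and Theorem 1.7 (2),
$$
\|\mathcal Hs\|_{H^1}\lesssim\ell^{-1/2},\qquad \|\mathcal H\mathcal Sf\|_{H^1}\lesssim(\ell^{-1/2}+\varepsilon^{1/6})\|f\|_{\mathcal Y}.
$$
For $\varepsilon$ below an absolute constant, the right side of (4.3) is therefore a contraction of the ball of radius $\delta$ in $\mathcal X$. Its fixed point satisfies $\|h\|_{H^1}+\|\mathfrak f(h)\|_{\mathcal Y}\lesssim\ell^{-1/2}$.

Let $u=Ue_1+v+w$ be the corresponding field. On $\varepsilon K$ we have $v=h=-s-w$, so $u=u_*$. Outside $\varepsilon K$, $u$ is an $H^1_{\rm loc}$ solution of the Navier–Stokes equations, hence smooth [6, Chapter IX].

The field $v$ has compact support and $w$ vanishes at infinity. Finally $\|\nabla(v+w)\|_{L^2}\lesssim\ell^{-1/2}$. Undoing the scaling proves the theorem. ∎

## 5. The force

In this section constants may depend on $K$, except those in Section 5.2.

### 5.1. Asymptotics of the inner problem

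We use the following facts on the plane exterior Stokes problem; see [4] and [6, Chapter V]. Let $g\in H^1(B_2)$ be divergence-free. There is a unique divergence-free field $\mathcal Eg$ with finite Dirichlet integral that equals $g$ on $K$ and is a Stokes flow in $\Omega$. It exerts no force on $K$ and has a limit $\mathsf m_K(g)$ at infinity. If $\bar g$ is the mean of $g$ on $B_2$, then
$$
\|\nabla\mathcal Eg\|_{L^2}+|\mathsf m_K(g)-\bar g|+\sup_{|z|\ge2}\big(|z||\mathcal Eg-\mathsf m_K(g)|+|z|^2|\nabla\mathcal Eg|\big)\lesssim\|\nabla g\|_{L^2(B_2)}. \tag{5.1}
$$

Apply this to the boundary values of a Stokes tensor with pole inside $K$, and subtract that tensor. We obtain a matrix $\mathsf Z$ of Stokes flows, vanishing on $K$, with
$$
\mathsf Z+E-\mathsf C_K=O(|z|^{-1}),\qquad \nabla(\mathsf Z+E)=O(|z|^{-2}).
$$
The flow $\mathsf ZX$ exerts the force $X$. For the disc,
$$
\mathsf Z=-E+\frac I{8\pi}-\frac{|z|^2I-2z\otimes z}{8\pi|z|^4}.
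$$

Let $E+\Theta$ be the Green tensor of the Stokes system in $B_2$ with pole at $0$. The matrix $\Theta$ is smooth on $\overline{B_2}$. Put
$$
h_X=-(E+\Theta)X\in\mathcal X,\qquad \mathsf A=\frac\ell{4\pi}I+\mathsf C_K+\Theta(0).
$$

**Lemma 5.1.** *Let $\varepsilon$ be small, let $X$ be the force exerted by the Stokes flow $h=\mathcal Hg$, and put $D=|X|+\|\nabla g\|_{L^2(B_{2\varepsilon})}$. With $g_\varepsilon=g(\varepsilon\,\cdot)$,*
$$
\|h-h_X\|_{\mathcal X}+|\mathsf AX+\mathsf m_K(g_\varepsilon)|\lesssim\varepsilon^{1/4}D .
$$

*Proof.* Let $X'=-\mathsf A^{-1}\mathsf m_K(g_\varepsilon)$, and define $D'$ as $D$ with $X'$ in place of $X$. Set
$$
h'(z)=\mathcal Eg_\varepsilon(z/\varepsilon)+\mathsf Z(z/\varepsilon)X'-(\Theta(z)-\Theta(0))X'.
$$
This is a Stokes flow in $B_2\setminus\varepsilon K$ exerting the force $X'$. Since $E(z)=E(z/\varepsilon)+\frac\ell{4\pi}I$, we have
$$
h'-h_{X'}=e(\cdot/\varepsilon),\qquad e=\mathcal Eg_\varepsilon-\mathsf m_K(g_\varepsilon)+(\mathsf Z+E-\mathsf C_K)X'.
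$$
By (5.1), $\|\nabla e\|_{L^{8/5}(\mathbb R^2)}\lesssim D'$. Scaling gives $\|\nabla(h'-h_{X'})\|_{L^{8/5}}\lesssim\varepsilon^{1/4}D'$.

We now compare $h'$ with $h$. On $\partial B_2$ their difference equals $e(\cdot/\varepsilon)$, which has zero flux and is $O(\varepsilon D')$ in $C^1(\{1\le|z|\le2\})$. On $\varepsilon K$ it equals $-(\Theta-\Theta(0))X'$.

Cutting off the stream functions of these two fields gives a divergence-free extension with Dirichlet norm $O(\varepsilon D')$. Stokes flows minimise this norm, so $\|\nabla(h-h')\|_{L^2}\lesssim\varepsilon D'$.

Interior regularity near the unit circle then gives $|X-X'|\lesssim\varepsilon D'$. Hence $D'\simeq D$, and the lemma follows because $|\mathsf A|\lesssim\ell$. ∎

### 5.2. The point force problem

For small $X$, Proposition 4.1 with $h=h_X$ gives a solution $u_X$ of the Navier–Stokes equations in the plane with force $-X\delta_0$. Its regular part at the origin is
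$$
\mathcal R(X)=\lim_{z\to0}\big(u_X-Ue_1+EX\big)=\mathcal S\mathfrak f(h_X)(0)-\Theta(0)X .
$$
We define $\mathsf G$ and $\mathcal Q$ by
$$
\mathcal R(X)=-\mathsf GX-\mathcal Q(X),\qquad \mathsf G=-D\mathcal R(0).
$$
They do not involve the obstacle. By Proposition 4.1, $\mathsf G$ is bounded, $\mathcal Q$ is analytic and $|\mathcal Q(X)|\lesssim|X|^2$.

### 5.3. Proof of Theorem 1.3

Let $h$, $f$ and $w$ be as in Section 4.3. By (4.2), the tensor $\mathbb T(Ue_1+w,p_1)-u\otimes u$ is divergence-free in all of $B_1$. Its flux through $\{|z|=\frac34\}$ therefore vanishes. Hence $F$ is exactly the force exerted by the Stokes flow $h$. In particular $|F|\lesssim\ell^{-1/2}$.

Apply Lemma 5.1 with $g=-s-w$. By Theorem 1.7 (2),
$$
D\lesssim|F|+\varepsilon+\varepsilon^{1/6}\|f\|_{\mathcal Y},\qquad \|f\|_{\mathcal Y}\lesssim\|h\|_{\mathcal X}\lesssim D .
$$
For small $\varepsilon$, both $D$ and $\|f\|_{\mathcal Y}$ are thus $O(|F|+\varepsilon)$.

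By Poincaré's inequality and Theorem 1.7 (2), the means of $w$ on $B_R$ and $B_{R/2}$ differ by $O(R^{1/6}\|f\|_{\mathcal Y})$. Summing over dyadic radii and using (5.1) gives
$$
|\mathsf m_K(w_\varepsilon)-w(0)|\lesssim\varepsilon^{1/6}\|f\|_{\mathcal Y}.
$$
Since $\mathfrak f$ is Lipschitz, Lemma 5.1 also gives $|w(0)-\mathcal S\mathfrak f(h_F)(0)|\lesssim\varepsilon^{1/4}D$. Combining these bounds with the second estimate of that lemma,
$$
\mathsf AF=\mathsf m_K(s_\varepsilon)+\Theta(0)F+\mathcal R(F)+O\big(\varepsilon^{1/6}(|F|+\varepsilon)\big).
$$
For small $\varepsilon$ this implies $\ell|F|\lesssim|\mathsf m_K(s_\varepsilon)|+\varepsilon$. Undoing the scaling gives (1.2). ∎

## 6. Computation of the matrix $\mathsf G$

### 6.1. An integral formula

The derivative of $u_X$ at $X=0$ has the form $X\mapsto-\mathcal GX$. The tensor $\mathcal G$ solves $\mathcal L\mathcal GX+\nabla p=X\delta_0$, and $\mathsf G=\lim_{z\to0}(\mathcal G-E)$.

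By (2.3), for almost every $k$ the transform of the vorticity of $\mathcal GX$ is bounded in $\eta$. It solves
$$
(ikV+|\xi|^2-\kappa k\partial_\eta)\,\tilde\omega=i\xi^\perp\cdot X. \tag{6.1}
$$
Assume $\kappa\neq0$. Non-zero solutions of the homogeneous equation have modulus $c\exp\big((k^2\eta+\eta^3/3)/\kappa k\big)$ and are unbounded. Hence $\tilde\omega=T[i\xi^\perp\cdot X]$, where
$$
T[g](\xi)=\int_0^\infty e^{-ikVt-\Phi}g(\xi_t)\,dt,\qquad \xi_t=(k,\eta+\kappa kt),
$$
$$
\Phi=\int_0^t|\xi_{t'}|^2dt'=t\Big(k^2+\big(\eta+\tfrac12\kappa kt\big)^2+\tfrac1{12}\kappa^2k^2t^2\Big).
$$
Thus $\tilde{\mathcal G}=|\xi|^{-2}\xi^\perp\otimes T[\xi^\perp]$. Note that
$$
\Phi\simeq t(|\xi|^2+\kappa^2k^2t^2),\qquad |\xi_t|^2\lesssim\Phi/t. \tag{6.2}
$$

We compare $\mathcal G$ with the tensor $E_1$ given by $\tilde E_1=\xi^\perp\otimes\xi^\perp/(|\xi|^2(1+|\xi|^2))$. The difference $E_1-E$ is continuous, and by rotation invariance its value at $0$ is $c_1I$ for some number $c_1$. The trace of $E_1$ is the Bessel kernel
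$$
\frac1{2\pi}K_0(|z|)=\frac1{2\pi}(-\log|z|+\log2-\gamma)+o(1).
$$
Hence $4\pi c_1=\log2-\gamma-\frac12$.

**Lemma 6.1.** *If $\kappa\ne0$, then $\tilde{\mathcal G}-\tilde E_1\in L^1$ and*
$$
\mathsf G-c_1I=\frac1{4\pi^2}\int(\tilde{\mathcal G}-\tilde E_1)\,d\xi=\int_0^\infty\Big(\mathsf N(t)-\frac{e^{-t}}{8\pi t}I\Big)dt,
$$
*where*
$$
\mathsf N(t)=\frac1{4\pi^2}\int e^{-ikVt-\Phi}\,\frac{\xi^\perp\otimes\xi_t^\perp}{|\xi|^2}\,d\xi .
$$
*Moreover $|\mathsf G(V,1)-\mathsf G(0,1)|\lesssim|V|$.*

*Proof.* Write $(1+|\xi|^2)^{-1}=\int_0^\infty e^{-t-t|\xi|^2}dt$. We check that the resulting double integral converges absolutely.

For $t\le1$, the two integrands differ by $O\big(t(1+|\xi|)e^{-ct|\xi|^2}\big)$. The integral of this in $\xi$ is $O(t^{-1/2})$.

For $t\ge1$, (6.2) bounds the integrand of $\mathsf N$ by $Ct^{-1/2}e^{-\Phi/2}|k\eta|^{-1/2}$. The integral of this in $\xi$ is $O_\kappa(t^{-3/2})$.

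Fubini's theorem gives the formula. When $\kappa=1$, the same two bounds hold for the derivative in $V$, which brings down a factor $kt$. ∎

*Remark.* For $\kappa=0$, (6.1) shows that $\mathcal G$ is the Oseen tensor. Its classical expansion gives $4\pi\mathsf G=\operatorname{diag}(\log4-\gamma,\ \log4-\gamma-1)$, and (1.2) becomes Lamb's drag formula.

### 6.2. Pure shear and proof of Corollary 1.4

Take $V=0$ and $\kappa=1$, and put $b=(1+t^2/12)^{1/2}$. Substituting $\eta=\beta k$ and integrating in $k$,
$$
\mathsf N(t)=\frac1{4\pi^2t}\int_{\mathbb R}\frac{(-\beta,1)\otimes(-\beta-t,1)}{(1+\beta^2)\big((\beta+t/2)^2+b^2\big)}\,d\beta .
$$
This is a Poisson integral evaluated at the point $(-t/2,b)$. At that point the harmonic extensions of $1/(1+\beta^2)$ and $\beta/(1+\beta^2)$ equal $1+b$ and $-t/2$, each divided by
$$
(1+b)^2+t^2/4=2(1+b)(2b-1).
$$
Therefore
$$
\mathsf N(t)=\frac1{8\pi t\,b(2b-1)}\begin{pmatrix}3-2b&\frac t{2(1+b)}\\[2pt]\frac t{2(1+b)}-t&1\end{pmatrix}.
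$$

For the off-diagonal entries, set $b=\cosh\varphi$, so that $dt/b=2\sqrt3\,d\varphi$. We have
$$
\int_0^\infty\frac{d\varphi}{b+1}=1,\qquad \int_0^\infty\frac{d\varphi}{2b-1}=\frac{2\pi}{3\sqrt3}.
$$
Partial fractions then give
$$
4\pi\mathsf G_{12}=\frac{2\pi}9-\frac{\sqrt3}6,\qquad 4\pi\mathsf G_{21}=4\pi\mathsf G_{12}-\frac{2\pi}3=-\frac{4\pi}9-\frac{\sqrt3}6 .
$$

For the diagonal entries, use $dt/(tb)=db/(b^2-1)$. First,
$$
4\pi(\mathsf G_{22}-\mathsf G_{11})=\int_1^\infty\frac{db}{(b+1)(2b-1)}=\frac23\log2 .
$$
Next, a primitive of $1/((b^2-1)(2b-1))$ is $\frac12\log(b-1)+\frac16\log(b+1)-\frac23\log(2b-1)$. So, as $t_0\to0$,
$$
8\pi\int_{t_0}^\infty\mathsf N_{22}\,dt=-\log t_0+\tfrac12\log3+\tfrac23\log2+o(1),\qquad \int_{t_0}^\infty\frac{e^{-t}}t\,dt=-\log t_0-\gamma+o(1).
$$
Hence $4\pi\mathsf G_{22}=\tau+\frac13\log2-\frac12$.

Since $4\pi\mathsf C_K=\frac12I$ for the disc, the matrix in Corollary 1.4 is $\ell I+4\pi(\mathsf C_K+\mathsf G(0,1))$. In the original variables we have $\bar s=Ve_1$, $\varepsilon=\kappa^{1/2}$ and $|F|\lesssim|V|+\kappa$.

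In (1.2), the quadratic term is $O(|F|^2/\varepsilon)$. By Lemma 6.1, replacing $\mathsf G(V/\varepsilon,1)$ by $\mathsf G(0,1)$ costs $O(|V||F|/\varepsilon)$. Both are within the stated error. ∎

### 6.3. Weak shear and proof of Corollary 1.5

**Lemma 6.2.** *As $\kappa\downarrow0$, we have $\mathsf G_{21}(1,\kappa)=\frac\kappa\pi\log\frac1\kappa+O(\kappa)$.*

*Proof.* We integrate $\tilde{\mathcal G}_{21}=-k|\xi|^{-2}T[\eta]$ first in $\eta$, using $\int|k||\xi|^{-2}d\eta=\pi$. The corresponding entry of $\tilde E_1$ is odd in $\eta$ and does not contribute.

By (6.2), $|T[\eta]|\lesssim1/W_0$ and $|T[g]|\lesssim W_0^{-2}\sup_\eta|g|$. The first bound shows that the region $|k|\le\kappa^2$ contributes $O(\kappa)$.

For $|k|>\kappa^2$, put $\lambda=ik+|\xi|^2$, so that $|\lambda|\ge W^2$. Applying the identity $T[g]=g/\lambda+\kappa k\,T[\partial_\eta(g/\lambda)]$ twice gives
$$
T[\eta]=\frac\eta\lambda+\kappa k\Big(\frac1{\lambda^2}-\frac{2\eta^2}{\lambda^3}\Big)+O\big(\kappa^2k^2W_0^{-2}W^{-5}\big).
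$$
The first term is odd in $\eta$. The remainder is $O(\kappa^{4/3}|k|^{-7/6})$ for $|k|\le1$ and $O(\kappa^2|k|^{-5})$ for $|k|\ge1$, so it contributes $O(\kappa)$.

The middle term contributes $O(\kappa)$ on $|k|\ge1$. On $\kappa^2<|k|<1$ we use $ik/\lambda=1-|\xi|^2/\lambda$ to write its part of $\tilde{\mathcal G}_{21}$ as $\kappa\big(|\xi|^{-2}+O(|\lambda|^{-1})\big)$. Since $\int|\lambda|^{-1}d\eta\lesssim|k|^{-1/2}$,
$$
\mathsf G_{21}=\frac\kappa{4\pi^2}\int_{\kappa^2<|k|<1}\frac\pi{|k|}\,dk+O(\kappa)=\frac\kappa\pi\log\frac1\kappa+O(\kappa).\qquad\blacksquare
$$

*Proof of Corollary 1.5.* For fixed $\alpha$, (1.2) gives $F=4\pi Ve_1/\ell+O(V/\ell^2)$. Inserting this into the second row of (1.2) yields
$$
F_2=-16\pi^2\mathsf G_{21}V/\ell^2+O(V/\ell^3).
$$
Here $\mathsf G$ is evaluated at $(1,\alpha)$ if $\alpha\le1$, and at $(\alpha^{-1/2},1)$ if $\alpha\ge1$. Lemma 6.2 gives the behaviour as $\alpha\to0$. Lemma 6.1 and Section 6.2 give the limit as $\alpha\to\infty$. ∎

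## 7. The far field

We prove Proposition 1.6. The statement is invariant under scaling, and constants may now depend on all parameters.

Let $\omega=\operatorname{curl}w$ and $P=\omega w^\perp$. Extend $q$ by zero on the obstacle. By (4.2), the field $u-Ue_1=v+w$ satisfies
$$
\mathcal L(v+w)+\nabla p_2=g-P\quad\text{in }\mathbb R^2
$$
for some $p_2$, where
$$
g=\big(-\Delta v+\nabla(\chi q)-\mathcal Ch\big)-\operatorname{div}(v\otimes v+v\otimes w+w\otimes v).
$$
The first bracket is supported in $\varepsilon K$ and equals $-\operatorname{div}\mathbb T(h,q)$ in $B_1$. So $g$ has compact support and $\tilde g(0)=-F$.

Since $\kappa\ne0$, we have $1/W\in L^2$. By Proposition 2.3, $\hat P$ is then a convolution in $k$ of an element of $L^2_kL^1_y$ with an element of $L^2_kC_0$. Hence $\tilde P$ is bounded and continuous.

Next, $P_1=\partial_y(w_1w_2)+\frac12\partial_x(w_1^2-w_2^2)$, and
$$
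\|\hat w\|_2\lesssim|k|^{-1/2}\|\hat\omega\|_1\lesssim|k|^{-5/6}.
$$
Therefore
$$
|\tilde P_1(k,0)|\lesssim|k|\int|l|^{-5/6}|k-l|^{-5/6}\,dl\lesssim|k|^{1/3},
$$
and $\tilde P_1(0)=0$.

Let $\varpi=\operatorname{curl}(v+w)$. By (2.3), $|\tilde\varpi|\lesssim1+|k|^{-1/3}$. As in Section 6.1, $\tilde\var\pi=T[i\xi^\perp\cdot(\tilde g-\tilde P)]$. Evaluate this at $\xi/R$ and replace $t$ by $R^{2/3}t$. Dominated convergence gives
$$
R^{-1/3}\tilde\varpi(\xi/R)\longrightarrow i\kappa kF_1\int_0^\infty te^{-\kappa^2k^2t^3/3}dt=i\,3^{-1/3}\Gamma(2/3)\,F_1\,\frac{\operatorname{sgn}(\kappa k)}{|\kappa k|^{1/3}} .
$$

The transform of $R^{2/3}(v+w)(R\,\cdot)$ is $-i\xi^\perp|\xi|^{-2}R^{-1/3}\tilde\varpi(\xi/R)$. For $R\ge1$ it is dominated by $C(1+|k|^{-1/3})/|\xi|$, which is locally integrable and tempered. So it converges in the sense of tempered distributions.

The limiting vorticity has a transform independent of $\eta$, so it is a sheet on $\{y=0\}$. Its strength is the one stated, because the inverse transform of $i\operatorname{sgn}(k)|k|^{-1/3}$ is $-\frac{\sqrt3}{2\pi}\Gamma(2/3)\operatorname{sgn}(x)|x|^{-2/3}$. ∎
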